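\documentclass[12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sma}{\wedge}
\newcommand{\TR}{\textnormal{TR}}
\newcommand{\TC}{\textnormal{TC}}
\newcommand{\HH}{\textnormal{HH}}
\DeclareMathOperator{\Spec}{Spec}
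\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}

\begin{frontmatter}

\title{$NK$--groups of cones and Bass' question in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bass asked in 1972 whether $K_n(R)=K_n(R[t])$ implies $K_n(R)=K_n(R[t_1,t_2])$. We show that the answer is no in every characteristic. For each $n\leq 0$ we give a normal graded counterexample over every field whose module of absolute differentials is finite dimensional, and in particular over every perfect field of characteristic $p$. In characteristic $0$ we also show that no fixed number of variables suffices. The method realizes topological Hochschild homology of projective varieties in the $K$-theory of cones. In characteristic $p$ it is applied to varieties which do not lift modulo $p^2$.
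\end{abstract}

\end{frontmatter}

\section{Introduction}

The algebraic $K$-theory of a regular ring does not change when polynomial variables are adjoined. For a singular ring $R$ the change is measured by the groups $NK_n(R)=K_n(R[t])/K_n(R)$ and their iterates $N^rK_n(R)$. For example,
\[ K_n(R[t_1,t_2]) \cong K_n(R)\oplus NK_n(R)\oplus NK_n(R)\oplus N^2K_n(R).\]
The ring $R$ is called $K_n$-regular if $N^rK_n(R)=0$ for all $r\geq1$. In 1972 Bass \cite[Question $(\mathrm{VI})_n$]{Ba} asked whether one variable is enough:
\begin{center}
\emph{Does $NK_n(R)=0$ imply $N^2K_n(R)=0$?}
\end{center}
For $n=0$ this asks whether projective $R[t_1,t_2]$-modules must be stably extended from $R$ as soon as projective $R[t]$-modules are.

The progress on this question has been in characteristic $0$. Corti\~nas, Haesemeyer, Walker and Weibel described $NK_*$ of a $\bQ$-algebra using Hochschild homology and the $cdh$ topology. They proved that the answer is yes for algebras essentially of finite type over a field of infinite transcendence degree over $\bQ$ \cite{CHWW1}, and that it is no for $n=0$ and a certain surface singularity over a number field \cite{CHWW2}. Gubeladze \cite{Gu} gave a short proof of the positive result for algebras of finite type, and Shen \cite{Sh} has related the question to Du Bois invariants. To our knowledge the question has remained open in positive characteristic.

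In characteristic $p$ one has to replace Hochschild homology by topological Hochschild homology $T(-)$ and use trace methods. The ring $R[t]$ is a pointed monoid algebra, so by Hesselholt and Madsen \cite{HM} there is an equivalence
\begin{equation}\label{eq:B}
T(R[t])\simeq T(R)\vee \big(T(R)\sma B\big),\qquad B=\bigvee_{m\geq1}(S^1/C_m)_+ .
\end{equation}
Splittings of this kind are what led Angeltveit and Gerhardt \cite{AG} to calculate $RO(S^1)$-graded $\TR$-groups, and they underlie the calculation of the $K$-theory of $\bZ[x]/(x^m)$ in \cite{AGH}. Here we use Equation \ref{eq:B} to produce rings with prescribed $NK$-groups.

For a field $k$ let $\rho(k)$ be the dimension of the space $\Omega^1_k$ of absolute K\"ahler differentials. In characteristic $0$ this is the transcendence degree of $k$. In characteristic $p$ it is the cardinality of a $p$-basis, so it is $0$ for every perfect field. Our main result is the following.

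\begin{theorem}\label{thm:main}
Let $k$ be a field of any characteristic with $\rho(k)<\infty$, and let $n\leq0$. There is a finitely generated normal graded domain $R$ with $R_0=k$, smooth over $k$ away from the vertex, such that:
\begin{enumerate}
\item $NK_n(R)=0$.
\item $N^2K_n(R)$ is a countably infinite direct sum of copies of $k$.
\item $NK_{n-1}(R)$ and $NK_{n-2}(R)$ are countably infinite direct sums of copies of $k$, and $NK_q(R)=0$ for $q<n-2$.
\end{enumerate}
\end{theorem}

In particular Bass' question for $K_0$ has a negative answer over $\bF_p$. It also has a negative answer over every algebraically closed field of characteristic $p$, however large, whereas the answer over $\mathbb{C}$ is positive. In characteristic $0$ the same method shows that no fixed number of variables detects $K_n$-regularity.

\begin{theorem}\label{thm:many}
Let $k$ be a field of finite transcendence degree over $\bQ$, let $n\leq 0$, and let $r\geq1$. There is a finitely generated normal graded domain $R$ with $R_0=k$, smooth away from the vertex, such that
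\[ K_n(R[t_1,\ldots,t_r])=K_n(R)\neq K_n(R[t_1,\ldots,t_{r+1}]).\]
\end{theorem}

Some hypothesis on $k$ is needed. Together with Proposition \ref{prop:large} below, which adapts Gubeladze's argument, Theorem \ref{thm:main} gives the following dichotomy.

\begin{corollary}\label{cor:dichotomy}
Let $k$ be a field. If $k$ has characteristic $p$, assume that $\rho(k)$ is not countably infinite. Then Bass' question has a positive answer for all finitely generated commutative $k$-algebras and all $n$ if and only if $\rho(k)$ is infinite.
\end{corollary}

We do not settle the question for fields of characteristic $p$ with $\rho(k)$ countably infinite, and we have no counterexample in a degree $n\geq1$.

The proof of Theorem \ref{thm:main} has two parts. First we show that for a smooth projective variety $Y$ and a suitable line bundle $\cF$, the lowest homotopy groups of $T(Y;\cF)$ occur, with a shift, in the $NK$-groups of a cone. A counterexample results if the bottom homotopy group is followed by two zero groups. In characteristic $p$ this is obstructed by B\"okstedt's class $\mu_0\in\pi_2T(\bF_p)$, which has to annihilate the bottom group. The second part is to find $Y$ for which it does. When $\cF$ is the canonical bundle, and $Y$ satisfies some simple vanishing conditions, we obtain
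\[ NK_n(R)\cong\bigoplus_{m\geq 1}\Ext^1(L_{Y/\bZ},\cO_Y)^\vee ,\]
where $L$ is the cotangent complex. So $NK_n(R)$ vanishes exactly when $Y$ has no nontrivial square-zero thickening by $\cO_Y$. This forces $Y$ to be rigid, to have no lift modulo $p^2$, and to use up all derivations of $k$ through its Kodaira--Spencer map. We construct such varieties by blowing up points and lines in $\bP^3$.

Several ingredients have close precedents. The $K$-theory of cones in characteristic $0$ was calculated in \cite{CHWW3}. Our filtration by homotopy orbits is in the spirit of the homotopy orbit to $\TR$ spectral sequence of \cite{AG} and of the weight decompositions in \cite{Sp}. Our threefolds are variants of the non-liftable threefolds of Achinger and Zdanowicz \cite{AZ}; see also \cite{LS}. The use of incidence configurations to prescribe deformation spaces goes back to Mn\"ev and Vakil \cite{Va}.

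Throughout, $K$ denotes nonconnective $K$-theory and $\TC$ denotes integral topological cyclic homology. Complexes are graded homologically, and an object is $c$-connective if its homotopy groups vanish in degrees less than $c$.

\subsection{Organization}
In \S\ref{s:square} we express the $NK$-groups of a cone as $\TC$ of a graded cyclotomic spectrum. In \S\ref{s:ss} we filter this by weight, and obtain a spectral sequence starting from homotopy orbits. In \S\ref{s:cones} we construct cones for which only weight $1$ contributes in low degrees. In \S\ref{s:rigid} we construct the rigid varieties and calculate their topological Hochschild homology in low degrees. Large fields are treated in \S\ref{s:large}, and in \S\ref{s:proofs} we prove Theorems \ref{thm:main} and \ref{thm:many}.

\section{The fundamental square}\label{s:square}

Let $k$ be a field and let $Y$ be a smooth, projective, geometrically connected $k$-scheme. Let $\cE$ be a nonzero vector bundle on $Y$ which is a quotient of a direct sum of copies of a very ample line bundle. Put
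\[ V=\Spec_Y\Sym\cE,\qquad R=\Gamma(V,\cO_V)=\bigoplus_{w\geq0}H^0(Y,\Sym^w\cE).\]
We call $R$ the \emph{cone} of $(Y,\cE)$. It is the section ring of the very ample line bundle $\cO(1)$ on $\bP(\cE)$. Hence it is a finitely generated normal graded domain with $R_0=k$. The map $V\to\Spec R$ is proper, contracts the zero section $Y$ to the vertex, and is an isomorphism elsewhere. Thus
\begin{equation}\label{eq:square}
\xymatrix{ Y\ar[r]\ar[d] & V\ar[d]\\ \Spec k\ar[r] & \Spec R}
\end{equation}
is an abstract blow-up square, up to a nilpotent thickening of $Y$.

The gradings on $R$ and $\Sym\cE$ give weight decompositions
\[ T(R)=\bigvee_{w\geq0} T(R)_w,\qquad T(V)=\bigvee_{w\geq0} T(V)_w \]
of spectra with $S^1$-action. The cyclotomic Frobenius at a prime $p$ takes weight $w$ to weight $pw$; see \cite[Appendix A]{AMMN}. The weight $0$ parts are $T(k)$ and $T(Y)$. So the total fiber of $T$ applied to Diagram \ref{eq:square} is the bounded below cyclotomic spectrum
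\[ M=\bigvee_{w\geq1}M_w,\qquad M_w=\fib\big(T(R)_w\to T(V)_w\big).\]

\begin{proposition}\label{prop:TC}
For $r\geq1$ there is an equivalence $N^rK(R)\simeq\TC(M\sma B^{\sma r})$.
\end{proposition}

\begin{proof}
By the Dundas--Goodwillie--McCarthy theorem \cite{DGM}, the fiber of the cyclotomic trace $K\to\TC$ is a truncating invariant. Land and Tamme \cite{LT} proved that every truncating invariant is nil-invariant and takes abstract blow-up squares to cartesian squares. So $K$ and $\TC$ have the same total fiber on the product of Diagram \ref{eq:square} with $\bA^r$. Now pass to the natural summand $N^r$. Since $Y$, $V$ and $\Spec k$ are regular, the total fiber of $N^rK$ is $N^rK(R)$. By Equation \ref{eq:B}, the total fiber of $N^r\TC$ is $\TC(M\sma B^{\sma r})$.
\end{proof}

We will estimate connectivity by means of ordinary Hochschild homology.

\begin{observation}\label{obs}
A bounded below $T(k)$-module $Z$ is $c$-connective if and only if $Z\sma_{T(k)}k$ is, and in that case the two have the same $\pi_c$. Moreover,
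\[ M_w\sma_{T(k)}k\simeq\fib\big(\HH(R/k)_w\to\HH(V/k)_w\big).\]
\end{observation}

\begin{lemma}\label{lem:tail}
The connectivity of $M_w$ tends to infinity with $w$.
\end{lemma}

\begin{proof}
The groups $\HH_j(R/k)$ are finitely generated $R$-modules. So are the groups $\HH_j(V/k)$, by the Hochschild--Kostant--Rosenberg (HKR) filtration and the properness of $V\to\Spec R$. The map between them is an isomorphism away from the vertex. So each homotopy group of its fiber is finite dimensional over $k$, and involves only finitely many weights. The fiber is bounded below, and Observation \ref{obs} applies.
\end{proof}

Let $\cT$ be the sheaf $U\mapsto T(U)$ on $Y$. It is a connective quasi-coherent $\cO_Y$-algebra. For a complex $\cG$ of vector bundles on $Y$ we write
\[ T(Y;\cG)=R\Gamma(Y,\cT\otimes_{\cO_Y}\cG),\qquad T_j(Y;\cG)=\pi_jT(Y;\cG).\]
This is topological Hochschild homology with coefficients in $\cG$. For a nonnegatively graded ring $A$, the weight $1$ part of the cyclic bar construction is the free cyclic object on the Hochschild complex of the $A_0$-bimodule $A_1$. Hence $T(A)_1\simeq S^1_+\sma T(A_0;A_1)$, naturally in $A$, and therefore
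\begin{equation}\label{eq:weight1}
\Sigma M_1\simeq S^1_+\sma C,\qquad C=\cofib\big(T(k;R_1)\to T(Y;\cE)\big).
\end{equation}

\section{The homotopy orbit to $NK$ spectral sequence}\label{s:ss}

Fix $r\geq1$. The wedge $M_{\geq w}=\bigvee_{v\geq w}M_v$ is a cyclotomic subspectrum of $M$. So the spectra
\[ F^w=\TC(M_{\geq w}\sma B^{\sma r}) \]
form a decreasing filtration of $F^1\simeq N^rK(R)$.

\begin{theorem}\label{thm:ss}
There are equivalences $F^w/F^{w+1}\simeq\Sigma(M_w\sma B^{\sma r})_{hS^1}$, and the connectivity of $F^w$ tends to infinity with $w$. Hence there is a strongly convergent spectral sequence
\[ E^1_{w,q}=\pi_{q-1}(M_w\sma B^{\sma r})_{hS^1}\Longrightarrow N^rK_q(R).\]
\end{theorem}

\begin{proof}
We use the formula of Nikolaus and Scholze \cite{NS},
\[ \TC(Z)=\fib\Big(\varphi-\mathrm{can}:Z^{hS^1}\to\prod_p(Z^{tC_p})^{hS^1}\Big),\]
valid for a bounded below cyclotomic spectrum $Z$.

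Suppose $k$ has characteristic $p$, and let $Z=(M_{\geq w}/M_{\geq w+1})\sma B^{\sma r}$. The homotopy groups of $Z$ are $\bF_p$-vector spaces. So only the prime $p$ contributes to the product, and $Z^{hS^1}$, $Z_{hS^1}$ and $Z^{tS^1}$ are $p$-complete. By \cite[Lemma II.4.2]{NS} the target of $\varphi-\mathrm{can}$ is $Z^{tS^1}$. The Frobenius of $Z$ is null because it raises weight. Thus
\[ \TC(Z)\simeq\fib(Z^{hS^1}\to Z^{tS^1})\simeq\Sigma Z_{hS^1}. \]
The last assertion about $F^w$ follows from Lemma \ref{lem:tail}, because $p$-complete $\TC$ takes $c$-connective cyclotomic spectra to $(c-1)$-connective spectra \cite[\S2]{CMM}.

Suppose $k$ has characteristic $0$, and let $Z=M_{\geq w}\sma B^{\sma r}$. Then $Z$ is rational, so $\TC(Z)=Z^{hS^1}$. The projection $S^1\to S^1/C_m$ is a rational equivalence. Hence $Z$ is induced from the trivial group and $Z^{tS^1}=0$. Thus $F^w\simeq\Sigma Z_{hS^1}$, and both assertions follow.
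\end{proof}

\begin{corollary}\label{cor:weight1}
Suppose $M_w$ is $n$-connective for all $w\geq2$. Then for $q\leq n$,
\[ N^rK_q(R)\cong\bigoplus_{m_1,\ldots,m_r\geq1}\ \bigoplus_{J\subset\{1,\ldots,r\}}\pi_{q-|J|}C .\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:ss} the spectrum $F^2$ is $(n+1)$-connective. So $N^rK_q(R)\cong\pi_q(F^1/F^2)$ for $q\leq n$. By Equation \ref{eq:weight1} we have $F^1/F^2\simeq C\sma B^{\sma r}$. The underlying spectrum of $B$ is $\bigvee_{m\geq1}(S^0\vee S^1)$.
\end{proof}

\section{Cones with prescribed $NK$--groups}\label{s:cones}

We now take $\cE$ to be a high cosyzygy of a given line bundle $\cF$ with respect to very positive line bundles. In weight $1$ we then see $\cF$ with a shift. In higher weights every contribution is pushed upwards, either by positivity or by the connectivity of derived symmetric powers.

\begin{theorem}\label{thm:cones}
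Let $Y$ be a smooth, projective, geometrically connected $k$-scheme of dimension $d$, and let $\cF$ be a line bundle on $Y$. Let $n\leq0$ and $\ell\geq2$ be integers with $H^\ell(Y,\cF)=0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\ell=d+n-2$ and $H^d(Y,\cF^{\otimes2})=0$.
\item[(b)] $k$ has characteristic $0$ and $2\ell>d$.
\end{enumerate}
Then there is a vector bundle $\cE$ on $Y$ whose cone $R$ satisfies, for all $r\geq1$ and $q\leq n$,
\[ N^rK_q(R)\cong\bigoplus_{m_1,\ldots,m_r\geq1}\ \bigoplus_{J\subset\{1,\ldots,r\}}T_{q-\ell-|J|}(Y;\cF).\]
\end{theorem}

We first construct $\cE$. Fix a very ample line bundle $\cO(1)$ on $Y$, and write $\Omega^i=\Omega^i_{Y/k}$. By Serre vanishing there is an $a\geq1$ such that
\begin{equation}\label{eq:serre}
H^s\big(Y,\Omega^i\otimes\cF^{\otimes j}\otimes\cO(e)\big)=0\quad\text{for $s>0$, $i\geq0$, $0\leq j\leq2$, $e\geq a$.}
\end{equation}
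If $\cG$ is a vector bundle then $\cG^\vee(e)$ is globally generated for large $e$. Dualizing, $\cG$ is a subbundle of a sum of copies of $\cO(e)$, and we may assume the quotient bundle is nonzero. Doing this $\ell$ times gives an exact sequence of vector bundles
\[ 0\to\cF\to P_{\ell-1}\to\cdots\to P_0\to\cE\to0 \]
in which $\cE\neq 0$ and each $P_i$ is a sum of copies of some $\cO(e_i)$ with $e_i\geq a$. Let $P$ be the complex $P_{\ell-1}\to\cdots\to P_0$, with $P_i$ in degree $i$. Then we have a cofiber sequence
\begin{equation}\label{eq:triangle}
P\to\cE\to\cF[\ell].
\end{equation}
Theorem \ref{thm:cones} follows from Corollary \ref{cor:weight1} and the next two lemmas.

\begin{lemma}\label{lem:w1}
For $q\leq0$ we have $\pi_qC\cong T_{q-\ell}(Y;\cF)$.
\end{lemma}

\begin{proof}
Let $e\geq a$. By the HKR filtration and Equation \ref{eq:serre}, the complex $\HH(Y/k;\cO(e))$ is connective with $\pi_0=H^0(Y,\cO(e))$. By Observation \ref{obs} the same holds for $T(Y;\cO(e))$. Hence $T(Y;P)$ is connective, and $H^0(Y,P_0)$ surjects onto $T_0(Y;P)$.

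It follows from Equation \ref{eq:triangle} that the map $T_q(Y;\cE)\to T_{q-\ell}(Y;\cF)$ is an isomorphism for $q<0$. Since $T(k;R_1)$ is connective, this proves the lemma for $q<0$. For $q=0$ the map is surjective, and its kernel is the image of $H^0(Y,P_0)$. This kernel is contained in the image of $R_1=H^0(Y,\cE)$. Conversely, the composite $R_1\to T_{-\ell}(Y;\cF)$ factors through $H^\ell(Y,\cF)=0$. So the kernel equals the image of $R_1$, and $\pi_0C\cong T_{-\ell}(Y;\cF)$.
\end{proof}

\begin{lemma}\label{lem:w2}
For $w\geq2$ the spectrum $M_w$ is $n$-connective.
\end{lemma}

\begin{proof}
The cofiber of $R_w\to\HH(R/k)_w$ is $1$-connective. So by Observation \ref{obs} it is enough to show that the cofiber of $R_w\to\HH(V/k)_w$ is $(n+1)$-connective.

Combine the HKR filtration with the sequence of differentials for $V\to Y$. This gives a finite filtration of $\HH(V/k)_w$ with graded pieces
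\[ G_{i,b}=R\Gamma\big(Y,\Omega^i\otimes\Lambda^b\cE\otimes\Sym^{w-b}\cE\big)[i+b],\qquad i\geq0,\ 0\leq b\leq w.\]
The piece $G_{0,0}$ has $\pi_0=R_w$ and no homotopy in positive degrees. We claim that $G_{i,b}$ is $(n+1)$-connective if $i+b>0$, and that $G_{0,0}$ has no homotopy in negative degrees $\leq n$. This will prove the lemma.

We use the following standard properties of derived symmetric powers of connective complexes \cite{Il}, \cite[\S25.2]{Lu}.
\begin{itemize}
\item For a vector bundle $\cE$ we have $\LSym^b(\cE[1])\simeq\Lambda^b\cE[b]$.
\item A cofiber sequence $\cG'\to\cG\to\cG''$ gives a finite filtration of $\LSym^w\cG$ with graded pieces $\LSym^{w-j}\cG'\otimes\LSym^j\cG''$.
\item If $\cG$ is $1$-connective then $\LSym^j\cG$ is $j$-connective. If $\cG$ is $\ell$-connective with $\ell\geq2$, and $j\geq1$, then $\LSym^j\cG$ is $(\ell+2j-2)$-connective. In characteristic $0$ it is $j\ell$-connective.
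\end{itemize}
By the first property,
\[ \bigoplus_b G_{i,b}\simeq R\Gamma\big(Y,\Omega^i[i]\otimes\LSym^w(\cE\oplus\cE[1])\big).\]
Put $W=k[\ell]\oplus k[\ell+1]$. Equation \ref{eq:triangle} gives a finite filtration of this complex, compatible with the decomposition by $b$, whose graded pieces are
\[ Q_j=R\Gamma\big(Y,\Omega^i[i]\otimes\LSym^{w-j}(P\oplus P[1])\otimes\cF^{\otimes j}\big)\otimes_k\LSym^j W\]
for $0\leq j\leq w$. If $j<w$, then $\LSym^{w-j}(P\oplus P[1])$ has a finite filtration by sums of complexes $\cO(e)[s]$ with $e\geq a$ and $s\geq0$. When $j=0$, the summand indexed by $b$ involves only shifts $s\geq b$. By Equation \ref{eq:serre}, that summand of $Q_0$ is $(i+b)$-connective. Since $n\leq0$, the claim follows once we show that $Q_j$ is $(n+1)$-connective for every $j\geq1$.

If $j=1$, or if $j=2<w$, then Equation \ref{eq:serre} shows that $Q_j$ is $\ell$-connective, which is enough. In the remaining cases we use that $R\Gamma(Y,-)$ lowers connectivity by at most $d$.

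Under hypothesis (b), for $j\geq2$ the complex $Q_j$ is $(2\ell-d)$-connective, and $2\ell-d\geq1$.

Under hypothesis (a), for $j\geq3$ the complex $Q_j$ is $(\ell+4-d)$-connective, and $\ell+4-d=n+2$. Finally, if $j=w=2$ then
\[ Q_2=R\Gamma(Y,\Omega^i\otimes\cF^{\otimes2})[i]\otimes_k\LSym^2W \]
is $(n+i)$-connective. For $i=0$ its homotopy group in degree $n$ is
\[ H^d(Y,\cF^{\otimes2})\otimes_k\pi_{\ell+2}\LSym^2W,\]
which is zero by assumption.
\end{proof}

\section{Absolutely rigid varieties}\label{s:rigid}

Write $L_Y$ for the cotangent complex of $Y$ over $\bZ$, $\Theta_Y$ for the tangent bundle of $Y$ over $k$, and $\omega_Y$ for the canonical bundle. The group $\Hom(L_Y,\cO_Y)$ consists of all derivations of $\cO_Y$, not only the $k$-linear ones. The group $\Ext^1(L_Y,\cO_Y)$ classifies square-zero extensions of the scheme $Y$ by $\cO_Y$ \cite[Chapitre III]{Il}.

\begin{defn}\label{def:rigid}
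A smooth projective $k$-scheme $Y$ is \emph{absolutely rigid} if it satisfies the following conditions.
\begin{enumerate}
\item $R\Gamma(Y,\cO_Y)=k$.
\item $H^0(Y,\Lambda^2\Theta_Y)=H^0(Y,\omega_Y^{-1})=0$.
\item $\Hom(L_Y,\cO_Y)=0$.
\item $\Ext^1(L_Y,\cO_Y)=0$.
\end{enumerate}
\end{defn}

\begin{proposition}\label{prop:THH}
Suppose $Y$ has dimension $d$ and satisfies conditions 1--3 of Definition \ref{def:rigid}. Then $T(Y;\omega_Y)$ is $(-d)$-connective, and
\[ T_{-d}(Y;\omega_Y)\cong k,\qquad T_{1-d}(Y;\omega_Y)=0,\]
while $T_{2-d}(Y;\omega_Y)$ is a $k$-vector space with dual $\Ext^1(L_Y,\cO_Y)$.
\end{proposition}

\begin{proof}
For a quasi-coherent complex $\cG$ put $D(\cG)=R\Gamma(Y,\cG\otimes\omega_Y)[d]$. The functor $D$ preserves connectivity, and by Serre duality the dual of $\pi_jD(\cG)$ is $\Ext^j(\cG,\cO_Y)$. We need to calculate $\pi_jD(\cT)$ for $j\leq2$.

The fiber of $T(\bZ)\to\bZ$ is $3$-connective \cite{Bo}. Hence so is the fiber of the map from $\cT$ to derived Hochschild homology over $\bZ$. The latter has an HKR filtration with graded pieces $(L\Lambda^iL_Y)[i]$, and the part of filtration $\geq3$ is $3$-connective. So we only need to consider $i\leq2$.

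For $i=0$, condition 1 says that $D(\cO_Y)\simeq k$. For $i=1$, the complex $D(L_Y[1])$ is $1$-connective, its $\pi_1$ vanishes by condition 3, and its $\pi_2$ has dual $\Ext^1(L_Y,\cO_Y)$.

For $i=2$, the complex $D((L\Lambda^2L_Y)[2])$ is $2$-connective. The dual of its $\pi_2$ is the space of alternating forms $\theta$ on the sheaf $\Omega^1_{Y/\bZ}$. For $c\in k$ the contraction $\theta(dc,-)$ is a global derivation of $\cO_Y$, so it vanishes by condition 3. Thus $\theta$ is a section of $\Lambda^2\Theta_Y$, and it vanishes by condition 2. So this complex is $3$-connective, and the result follows.
\end{proof}

\begin{theorem}\label{thm:rigid}
If $\rho(k)<\infty$, there are absolutely rigid varieties over $k$ of arbitrarily large dimension.
\end{theorem}

We first construct a threefold. Let $F$ be the prime field of $k$, let $\rho=\rho(k)$, and choose $c_1,\ldots,c_\rho\in k$ such that the $dc_i$ form a basis of $\Omega^1_k$. Regard $\bA^3$ as the set of points $(x:y:z:1)$ of $\bP^3$. Put
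\[ G=\begin{cases}\{0,1\}^3 & \text{if $F=\bQ$,}\\ \bF_p^{\,3} & \text{if $F=\bF_p$.}\end{cases}\]
Let $\cL$ be the set of lines in $\bP^3$ joining two points of $G$. Let $S_0\subset\bP^3(F)$ consist of $G$ together with all points where two lines of $\cL$ meet, and let
\[ S=S_0\cup\{(c_1,0,0),\ldots,(c_\rho,0,0)\}\subset\bP^3(k).\]
The set $S_0$ contains the three coordinate points at infinity. Together with $(0,0,0)$ and $(1,1,1)$ they form a projective frame, which we call the standard frame.

Let $X_1$ be the blow-up of $\bP^3_k$ at $S$. The strict transforms of the lines of $\cL$ are pairwise disjoint in $X_1$. Let $X$ be the blow-up of $X_1$ along their union.

To study thickenings of $X$ we use the following well-known fact; compare \cite{LS,AZ}.

\begin{lemma}\label{lem:lift}
Let $k'$ be a square-zero extension of $k$ by $k$. Let $f:\tilde Z\to Z$ be the blow-up of a smooth $k$-scheme along a smooth center $\Sigma$ of pure codimension at least $2$. Then every flat lift of $\tilde Z$ to $k'$ is the blow-up of a flat lift of $Z$ along a flat lift of $\Sigma$.
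\end{lemma}

\begin{proof}
Let $\tilde Z'$ be a flat lift. Since $Rf_*\cO_{\tilde Z}=\cO_Z$, the sheaf $f_*\cO_{\tilde Z'}$ is the structure sheaf of a flat lift $Z'$ of $Z$. The exceptional divisor $E$ is a bundle of projective spaces of positive dimension, and $\cO_E(E)$ has degree $-1$ on the fibers. So $\cO_E(E)$ has no cohomology, and $E$ lifts uniquely to a relative Cartier divisor $E'$.

We have $Rf_*\cO(-E)=I_\Sigma$. Hence $f_*\cO(-E')$ is the ideal of a flat lift $\Sigma'\subset Z'$ of $\Sigma$, and by Nakayama's lemma this ideal generates $\cO(-E')$. We obtain a map from $\tilde Z'$ to the blow-up of $Z'$ along $\Sigma'$. It is a map of flat lifts which reduces to the identity, so it is an isomorphism.
\end{proof}

\begin{proposition}\label{prop:threefold}
The threefold $X$ is absolutely rigid.
\end{proposition}

\begin{proof}
Condition 1 holds because $X$ is obtained from $\bP^3$ by blowing up smooth centers.

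\emph{Condition 2.} Let $j\in\{2,3\}$. A section of $\Lambda^j\Theta_X$ determines a section $\theta$ of $\Lambda^j\Theta_{\bP^3}$, since the centers have codimension at least $2$. Let $x\notin S$ be a geometric point of a line $\lambda\in\cL$. At the point of $X$ above $x$ corresponding to a normal direction $u$, the differential of $X\to\bP^3$ has image the plane spanned by $\lambda$ and $u$. So $\theta(x)$ lies in $\Lambda^j$ of each of these planes, and therefore $\theta(x)=0$. Thus $\theta$ vanishes on every line of $\cL$.

Now $\Lambda^2\Theta_{\bP^3}=\Omega^1(4)\subset\cO(3)^{\oplus4}$ and $\Lambda^3\Theta_{\bP^3}=\cO(4)$. So it is enough to see that a form of degree at most $4$ vanishing on all lines of $\cL$ is zero. Each of the six face planes of the cube $\{0,1\}^3$ contains six distinct lines of $\cL$, namely four edges and two diagonals. The form therefore vanishes on six distinct planes, and so it is zero.

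\emph{Condition 3.} A derivation $\delta$ of $\cO_X$ descends to derivations of $\cO_{X_1}$ and $\cO_{\bP^3}$, since these are the direct images of $\cO_X$. On $X_1$ it preserves the ideal of each exceptional divisor $E$, because $H^0(E,\cO_E(E))=0$. So on $\bP^3$ it preserves the ideal of each point of $S$.

Let $\partial$ be the restriction of $\delta$ to $k$, and extend $\partial$ to $\bP^3_k$ by acting on coefficients. Then $\delta-\partial$ is a $k$-linear vector field vanishing on the standard frame, so $\delta=\partial$. Since $\partial$ preserves the ideal of $(c_i,0,0)$, we get $\partial c_i=0$ for all $i$. Hence $\partial=0$.

\emph{Condition 4.} Let $X'$ be a square-zero extension of $X$ by $\cO_X$. By condition 1, the ring $k'=\Gamma(X',\cO_{X'})$ is a square-zero extension of $k$ by $k$, and $X'$ is a flat lift of $X$ to $k'$. Apply Lemma \ref{lem:lift} twice, and use that $\bP^3_{k'}$ is the only flat lift of $\bP^3_k$. We find that $X'$ is obtained from $\bP^3_{k'}$ by blowing up a lift $S'$ of $S$, and then blowing up lifts of the strict transforms of the lines.

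If a line of $\cL$ contains $s$ points of $S$, then $s\geq2$ and its strict transform has normal bundle $\cO(1-s)^{\oplus2}$. This bundle has no sections, so the lift of the strict transform is unique. Hence $X'$ is determined by $S'$. The lifted curve maps isomorphically onto a line in $\bP^3_{k'}$. It meets each of the $s$ lifted exceptional divisors in a $k'$-point, so this line passes through the corresponding points of $S'$. In other words, \emph{points of $S$ lying on a line of $\cL$ have collinear lifts}.

After a change of coordinates we may assume that the standard frame lifts to the standard frame. If two points of $G$ differ in only one coordinate, they are collinear with the corresponding coordinate point at infinity. So their lifts also differ only in that coordinate. Hence the lift of $(i,j,l)\in G$ has the form $(x_i,y_j,z_l)$, where $x_0=y_0=z_0=0$ and $x_1=y_1=z_1=1$. In particular the cube $\{0,1\}^3$ lifts to itself.

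Suppose $F=\bF_p$. The point $(1:-1:0:0)$ is the intersection of the line through $(1,0,0)$ and $(0,1,0)$ with the line through $(1,0,1)$ and $(0,1,1)$. So it lifts to $(1:-1:0:0)$. It is collinear with $(i+1,0,0)$ and $(i,1,0)$, which gives
\[ x_{i+1}=x_i+1\qquad\text{for all $i\in\bF_p$.}\]
Summing over $i$ shows that $p=0$ in $k'$, and then $x_i=i$. By symmetry $y_j=j$ and $z_l=l$.

In every characteristic, then, $k'$ is an $F$-algebra and each point of $G$ lifts to the point with the same coordinates in $F\subset k'$. The same follows for the lines of $\cL$, and hence for all of $S_0$. The point $(c_i,0,0)$ lies on the $x$-axis, so it lifts to $(c_i',0,0)$ for some lift $c_i'\in k'$ of $c_i$.

The field $k$ is formally smooth over $F$, and the $dc_i$ form a basis of $\Omega^1_k$. So there is a ring section $\sigma:k\to k'$ with $\sigma(c_i)=c_i'$ for all $i$. Then $S'=\sigma(S)$, and therefore $X'\cong X\otimes_{k,\sigma}k'$ as lifts of $X$. Thus $X'$ retracts onto $X$, and the extension is trivial.
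\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $X_F$ be the threefold constructed above for the field $F$ in place of $k$. Since $\Omega^1_F=0$, the transitivity triangle for $X_F\to\Spec F\to\Spec\bZ$ shows that $H^i(X_F,\Theta_{X_F})$ injects into $\Ext^i(L_{X_F},\cO_{X_F})$ for $i=0,1$. So these groups vanish.

Let $Z$ be a product of any number of copies of $X_F\otimes_Fk$, and put $Y=X\times_kZ$. None of the factors of $Y$ has a nonzero vector field, so conditions 1 and 2 for $Y$ follow from the K\"unneth formula. There is a cofiber sequence
\[ \mathrm{pr}_X^*L_X\to L_Y\to\mathrm{pr}_Z^*\Omega^1_{Z/k}.\]
The structure sheaves of $X$ and $Z$ have cohomology $k$. So applying $\Ext^i(-,\cO_Y)$ to the outer terms gives $\Ext^i(L_X,\cO_X)$ and $H^i(Z,\Theta_Z)$. Both vanish for $i=0,1$, which gives conditions 3 and 4.
\end{proof}

\section{Large fields}\label{s:large}

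In characteristic $0$ the following result is contained in \cite{CHWW1}. The proof is an adaptation of the argument of Gubeladze \cite{Gu}.

\begin{proposition}\label{prop:large}
Suppose every finitely generated subfield of $k$ is contained in a subfield $k_0$ such that $k/k_0$ is separable and $\Omega^1_{k/k_0}$ is infinite dimensional. Let $R$ be a finitely generated commutative $k$-algebra and let $n\in\bZ$. If $NK_n(R)=0$ then $R$ is $K_n$-regular.

The hypothesis holds if $k$ has characteristic $0$ and $\rho(k)$ is infinite, or if $k$ has characteristic $p$ and $\rho(k)$ is uncountable.
\end{proposition}

\begin{proof}
We use two injectivity statements, for a finitely generated algebra $A$ over a field $E$.

First, $K_n(A[s])\to K_n(A\otimes_EE(s))$ is injective. Indeed, an element of the kernel comes from $K$-theory with supports in $\{g=0\}$ for some nonzero $g\in E[s]$. So it extends to a class in $K_n(\bP^1_A)$ which vanishes at $\infty$. By the projective bundle formula, the restriction of any class in $K_n(\bP^1_A)$ to $\bA^1_A$ is the pullback of its value at $\infty$.

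Second, $NK_n(A)\to NK_n(A\otimes_EE')$ is injective for every separable field extension $E'/E$. For finite extensions this is van der Kallen's \'etale descent for $NK$ \cite{vdK}. (Negative degrees reduce to positive ones, because $NK_{n-1}(A)$ is a natural summand of $NK_n(A[u,u^{-1}])$.) In general $E'$ is a filtered colimit of nonzero smooth $E$-algebras, and each of these maps to a finite separable extension of $E$.

Now it suffices to show that $NK_n(R[s_1,\ldots,s_r])=0$ for all $r$. Any element of this group comes from $A[s_1,\ldots,s_r]$, where $R=A\otimes_{k_0}k$ for some $k_0$ as in the statement. Choose $b_1,\ldots,b_r\in k$ with linearly independent differentials in $\Omega^1_{k/k_0}$. Then the $b_i$ are algebraically independent over $k_0$, and $k$ is separable over $k_1=k_0(b_1,\ldots,b_r)$. By the two statements above, the maps
\[ NK_n(A[s_1,\ldots,s_r])\to NK_n(A\otimes_{k_0}k_1)\to NK_n(R)=0 \]
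given by $s_i\mapsto b_i$ are injective.

For the last assertion, in characteristic $0$ we may take $k_0$ to be finitely generated. In characteristic $p$ we take $k_0$ to be a countable elementary subfield containing the given generators. Then $k/k_0$ is separable, and $\Omega^1_{k/k_0}$ has uncountable dimension.
\end{proof}

\section{The $NK$--groups in degrees at most $n$}\label{s:proofs}

We can now calculate the groups we are after. The next result shows that $NK_n$ of a suitable cone measures the first order thickenings of a projective variety.

\begin{theorem}\label{thm:thick}
Let $n\leq0$, and let $Y$ be a smooth projective $k$-scheme of dimension $d\geq4-n$ satisfying conditions 1--3 of Definition \ref{def:rigid}. Then there is a vector bundle on $Y$ whose cone $R$ satisfies
\[ NK_q(R)\cong\begin{cases}
\bigoplus_{m\geq1}\Ext^1(L_Y,\cO_Y)^\vee & \text{for $q=n$,}\\
\bigoplus_{m\geq1}k & \text{for $q=n-1$ and $q=n-2$,}\\
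0 & \text{for $q<n-2$,}\end{cases}\]
and
\[ N^2K_n(R)\cong\bigoplus_{m_1,m_2\geq1}\big(k\oplus\Ext^1(L_Y,\cO_Y)^\vee\big).\]
\end{theorem}

\begin{proof}
Condition 3 says that the Kodaira--Spencer map embeds the derivations of $k$ in $H^1(Y,\Theta_Y)$. So $\rho(k)$ is finite, $L_Y$ is a perfect complex, and $\Ext^1(L_Y,\cO_Y)$ is finite dimensional.

Put $\cF=\omega_Y$ and $\ell=d+n-2$. Then $2\leq\ell<d$. By Serre duality and conditions 1 and 2, the groups $H^\ell(Y,\omega_Y)$ and $H^d(Y,\omega_Y^{\otimes2})$ vanish. So Theorem \ref{thm:cones}(a) applies. Since $n-\ell=2-d$, the formulas follow by inserting the groups from Proposition \ref{prop:THH}.
\end{proof}

If $k$ is perfect of characteristic $p$ and $Y$ lifts to $W_2(k)$, then the lift is a nontrivial square-zero extension of $Y$ by $\cO_Y$, and so $NK_n(R)\neq0$. The use of non-liftable varieties is therefore unavoidable in this construction.

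\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:rigid} there is an absolutely rigid variety $Y$ over $k$ of dimension at least $4-n$. Let $R$ be the cone given by Theorem \ref{thm:thick}. It is a finitely generated normal graded domain with $R_0=k$. The complement of its vertex is isomorphic to $V\smallsetminus Y$, which is smooth over $k$. Since $\Ext^1(L_Y,\cO_Y)=0$, the groups $NK_q(R)$ and $N^2K_n(R)$ are as stated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
Apply Theorem \ref{thm:main} if $\rho(k)$ is finite, and Proposition \ref{prop:large} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Let $\Gamma$ be the genus $2$ curve $y^2=x^5-x$ over $\bQ$. Let $\vartheta$ be the line bundle of the divisor $(0,0)+(1,0)-\infty$. This is an even theta characteristic: we have $\vartheta^{\otimes2}\cong\omega_\Gamma$, and $\vartheta$ has no cohomology. By the HKR filtration, $\HH(\Gamma/\bQ;\vartheta^{-1})$ is an extension of $R\Gamma(\vartheta^{-1})=\bQ^2[-1]$ by $R\Gamma(\vartheta)[1]=0$.

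Let $Y=\Gamma^d\otimes_\bQ k$, and let $\cF$ be the external tensor product of $d$ copies of $\vartheta^{-1}$. Then $\cF$ has cohomology only in degree $d$. Topological Hochschild homology of a $\bQ$-scheme is its Hochschild homology over $\bQ$, and $\HH_j(k/\bQ)=\Omega^j_k$. So the K\"unneth formula gives
\[ T_j(Y;\cF)\cong\big(\Omega^{j+d}_k\big)^{\oplus2^d}.\]
Put $\rho=\rho(k)$ and $\ell=d+n-\rho-r-1$. Choose $d$ so large that $\ell\geq2$ and $2\ell>d$. Since $\ell<d$, Theorem \ref{thm:cones}(b) gives a cone $R$ with
\[ N^sK_n(R)\cong\bigoplus_{m_1,\ldots,m_s\geq1}\ \bigoplus_{J\subset\{1,\ldots,s\}}\big(\Omega_k^{\rho+r+1-|J|}\big)^{\oplus2^d}\]
for all $s\geq1$. We have $\Omega^j_k=0$ for $j>\rho$, while $\Omega^\rho_k\neq0$. So this group is zero for $s\leq r$ and nonzero for $s=r+1$.
\end{proof}

\end{document}
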